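\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\NN{\mathbb{N}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\Red{\operatorname{Red}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\one{\mathbf{1}}

\title{Hook length inequalities for posets and diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hook length formula for $d$-complete posets is the equality case of an inequality that holds, coefficient by coefficient, for every finite poset. The inequality contains the Bj\"orner--Wachs bound and the naive hook length bound for skew shapes. It implies that Peterson's product is a lower bound for the number of reduced words of every fully commutative element of a simply laced Coxeter group. We also prove that the Specht module of an arbitrary set of $n$ cells has dimension at least $n!$ divided by the product of its hook lengths. This gives a hook length bound for the number of reduced words of every permutation. In each setting we determine when equality occurs.
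\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Frame, Robinson and Thrall \cite{FRT} counted the standard Young tableaux of a shape $\lambda$ with $n$ cells:
\begin{equation}\label{eq:FRT}
f^\lambda=\frac{n!}{\prod_{x\in\lambda}h(x)}.
\end{equation}
The left side is both the number of linear extensions of a poset and the dimension of a Specht module. With the first reading, Peterson and Proctor \cite{Proctor2014} extended the formula to $d$-complete posets $P$, in the stronger form
\begin{equation}\label{eq:PP}
\sum_{\sigma}q^{|\sigma|}=\prod_{x\in P}\frac1{1-q^{h(x)}},
\end{equation}
where $\sigma$ ranges over the $P$-partitions. The first fully detailed proof of \eqref{eq:PP} is due to Kim and Yoo \cite{KY}, who used $q$-integrals and Proctor's classification. Naruse and Okada \cite{NO} proved a skew version by equivariant $K$-theory. Nguyen, Vulakh and Woodruff \cite{NVW} extended the RSK correspondence to $d$-complete posets and so obtained an elementary proof of the formula for linear extensions.

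Outside this class, two inequalities of the same form are known for the number $e(P)$ of linear extensions. Bj\"orner and Wachs \cite{BW} proved $e(P)\ge n!/\prod_x\#\{y:y\le x\}$ for every $n$-element poset. This is exact only for forests, so it does not recover \eqref{eq:FRT}. Morales, Pak and Panova \cite{MPP} deduced from Naruse's formula that $f^{\lambda/\mu}\ge n!/\prod_x h(x)$ for a skew shape with $n$ cells. By \cite{NO}, the same deduction works for order ideals of $d$-complete posets.

In this paper we extend \eqref{eq:FRT}, as an inequality, to all posets and to the Specht modules of all diagrams. In Section~\ref{sec:prelim} we define the \emph{admissible hook functions} $h:P\to\ZZ_{>0}$ of a finite poset by a recursion along a partition of $P$ into chains. All the hook lengths mentioned so far are admissible.

\begin{thm}[Hook length inequality for posets]\label{thm:poset}
Let $P$ be a poset with $n$ elements and let $h$ be an admissible hook function of $P$. Then
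\[
\sum_\sigma q^{|\sigma|}\ \ge\ \prod_{x\in P}\frac1{1-q^{h(x)}}\quad\text{coefficientwise,}
\qquad\text{and}\qquad
e(P)\ \ge\ \frac{n!}{\prod_{x\in P}h(x)}.
\]
If one of these is an equality, then so is the other. Equality holds for some admissible $h$ if and only if $P$ is $d$-complete.
\end{thm}

We prove a multivariate version in Theorem~\ref{thm:colored}. Writing $\Red(w)$ for the set of reduced words of $w$, we obtain the following extension of Peterson's formula, together with its converse.

\begin{cor}\label{cor:FC}
Let $w$ be a fully commutative element of a simply laced Coxeter group, finite or infinite. Then
\[
|\Red(w)|\ \ge\ \frac{\ell(w)!}{\prod_{\beta>0,\ w^{-1}\beta<0}\hgt(\beta)},
\]
with equality if and only if $w$ is dominant minuscule.
\end{cor}

We turn to the second reading of \eqref{eq:FRT}. A \emph{diagram} is any finite set $D$ of cells in $\ZZ^2$. Its Specht module \cite{JP} is defined by the row and column symmetrizers, and we denote its dimension over $\CC$ by $f^D$. The hook of $x\in D$ consists of $x$, the cells of $D$ to its right in the same row, and the cells of $D$ below it in the same column. Let $h(x)$ be the size of this hook.

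\begin{thm}[Hook length inequality for diagrams]\label{thm:diagram}
For every diagram $D$ with $n$ cells,
\[
f^D\ \ge\ \frac{n!}{\prod_{x\in D}h(x)}.
\]
Equality holds if and only if each component of $D$ becomes a Young diagram when the rows and columns that it does not meet are deleted.
\end{thm}

Here the components are the classes of the equivalence relation generated by sharing a row or a column. For the symmetric group, Theorem~\ref{thm:diagram} lets us drop full commutativity.

\begin{cor}\label{cor:perm}
For every permutation $w$ with Rothe diagram $D(w)$,
\[
|\Red(w)|\ \ge\ \frac{\ell(w)!}{\prod_{x\in D(w)}h(x)},
\]
with equality if and only if $w$ is a direct sum of $132$-avoiding permutations.
\end{cor}

For the longest permutation, the equality is Stanley's formula \cite{Stanley1984}.

Theorem~\ref{thm:poset} is proved by a piecewise linear injection. We start from the description of RSK by toggles, due to Pak \cite{Pak} for shapes (see also \cite{Hopkins}) and to \cite{NVW} for $d$-complete posets. For other posets, toggling no longer changes the diagonal sums linearly. Our observation is that the error always has the same sign, so it can be absorbed in the entry being inserted. No classification is used.

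Theorem~\ref{thm:diagram} is proved by adding one row at a time. We bound the rank of a positive operator from below by its trace divided by its norm, and we bound the norm by an eigenvalue of the Capelli operator. These eigenvalues are classical \cite{HU}, and their relation to the hook lengths of Young diagrams is known; see for example \cite{BT}.

Section~\ref{sec:prelim} contains the definitions and the results that we quote. In Section~\ref{sec:toggle} we compute the error made by a toggle. Section~\ref{sec:ineq} constructs the injection, and Section~\ref{sec:eq} decides when it is a bijection. In Section~\ref{sec:capelli} we estimate the Capelli operator, and in Section~\ref{sec:diagram} we apply the estimate to diagrams and permutations.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notation}

All posets are finite. A \emph{filter} is an upward closed subset. Let $\OO(P)$ be the cone of order-reversing maps $\sigma:P\to\RR_{\ge0}$, and put $|\sigma|=\sum_x\sigma(x)$. The integer points of $\OO(P)$ are the \emph{$P$-partitions}. Cutting $\OO(P)$ into one simplicial cone for each linear extension gives, for $n=|P|$,
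\begin{equation}\label{eq:volume}
\frac{e(P)}{n!}=\int_{\OO(P)}\exp(-|\sigma|)\,d\sigma=\lim_{q\to1^-}(1-q)^n\sum_\sigma q^{|\sigma|}.
\end{equation}
We write $\one_v$ for the unit vector of $\RR^P$ indexed by $v$, and $\langle\ ,\ \rangle$ for the standard inner product. Vectors are compared entrywise.

\subsection{Colored posets}

\begin{defn}\label{def:coloring}
A \emph{coloring} of $P$ consists of a simple graph $\Gamma$ and a surjection $c$ from $P$ to the vertices of $\Gamma$ with the following properties.
\begin{enumerate}
\item[(C1)] Elements with equal or adjacent colors are comparable.
\item[(C2)] If $y$ covers $x$, then $c(x)$ and $c(y)$ are adjacent.
\item[(C3)] If $x<x'$ are consecutive elements of color $i$, then the set
\[
\{y: x<y<x',\ c(y)\text{ is adjacent to }i\},
\]
called the \emph{gap} between $x$ and $x'$, has at least two elements.
\end{enumerate}
The largest element of each color is called a \emph{top}. The coloring is \emph{flat} if every gap has exactly two elements, and above each top there is at most one element of adjacent color.
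\end{defn}

Every poset has a coloring: give the elements distinct colors and let $\Gamma$ be the Hasse diagram. We call this the \emph{trivial coloring}.

Let $W$ be the simply laced Coxeter group with diagram $\Gamma$, simple reflections $s_i$ and simple roots $\alpha_i$. Given a linear extension $y_1,\dots,y_n$ of $P$, with smaller elements first, put
\begin{equation}\label{eq:roots}
w=s_{c(y_1)}\cdots s_{c(y_n)},\qquad
\beta_{y_k}=s_{c(y_1)}\cdots s_{c(y_{k-1})}\alpha_{c(y_k)}.
\end{equation}
Recall that an element of $W$ is \emph{fully commutative} if its reduced words differ only by commutations. It is \emph{dominant minuscule} if there is a dominant integral weight from which the letters $s_i$ of a reduced word, applied from right to left, each subtract exactly $\alpha_i$. We use the following dictionary.

\begin{thm}[Stembridge \cite{Stembridge1996,Stembridge2001}, Proctor \cite{Proctor1999}]\label{thm:dictionary}
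\leavevmode
\begin{enumerate}
\item The element $w$ in \eqref{eq:roots} is fully commutative of length $n$, and its reduced words correspond bijectively to the linear extensions of $P$. Every fully commutative element of a simply laced Coxeter group arises in this way, with $\Gamma$ the diagram of its support.
\item The element $w$ is dominant minuscule if and only if the coloring is flat.
\item A poset has a flat coloring if and only if it is $d$-complete.
\end{enumerate}
\end{thm}

The reader may take (3) as the definition of $d$-complete posets. By (1), the $\beta_x$ are the positive roots made negative by $w^{-1}$. For a flat coloring, $\hgt(\beta_x)$ is the hook length in \eqref{eq:PP}; see \cite[Section~2]{NO}.

\subsection{Hook functions}

Fix a coloring of $P$. For $v\in P$, let $v^+$ be the next larger element of the same color. Let $N(v)$ be the set that contains, for each color adjacent to $c(v)$ which occurs above $v$, the smallest element of that color above $v$. Every upper cover of $v$ lies in $N(v)$.

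\begin{defn}\label{def:array}
A \emph{hook array} is a family of vectors $a_v\in\ZZ^P$, for $v\in P$, such that $a_v(v)=1$, $a_v(x)=0$ unless $x\ge v$, and each $v$ satisfies at least one of the following conditions.
\begin{enumerate}
\item[(H1)] $a_v\ge \one_v+\sum_{u\in N(v)}a_u-a_{v^+}$, where $a_{v^+}=0$ if $v$ is a top.
\item[(H2)] $v$ is a top, and $a_v\ge \one_v+a_u$ for every upper cover $u$ of $v$.
\end{enumerate}
Let $b_i$ be the smallest element of color $i$. The \emph{hook vector} and the \emph{hook length} of $x\in P$ are
\[
\eta_x=\sum_i a_{b_i}(x)\,\alpha_i,\qquad h(x)=\sum_i a_{b_i}(x).
\]
A function $h$ obtained from some coloring and some hook array is an \emph{admissible hook function}.
\end{defn}

Hook arrays are computed from the top of $P$ downward. Lemma~\ref{lem:injection} will show that their entries are nonnegative and that $h(x)\ge1$.

\begin{example}\label{ex:BW}
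Take the trivial coloring and let $a_v$ be the indicator vector of $\{x:x\ge v\}$. Then (H2) holds, and $h(x)=\#\{y:y\le x\}$ is the hook length of Bj\"orner and Wachs.
\end{example}

\begin{example}\label{ex:root}
The \emph{root array} of a coloring is defined by equality in (H1) for all $v$. Its hook vectors are $\eta_x=\beta_x$. To see this, add the elements $y_n,y_{n-1},\dots,y_1$ in turn and follow the vector $\sum_i a_{u_i}(x)\alpha_i$, where $u_i$ is the most recently added element of color $i$. This vector equals $\alpha_{c(x)}$ just after $x$ is added. By (H1), adding a further element of color $i$ applies $s_i$ to it.

An order ideal of a $d$-complete poset inherits a coloring with the same roots $\beta_x$. Hence the usual hook lengths of skew shapes, and of skew $d$-complete posets, are admissible.
\end{example}

\begin{example}
Using both rules can improve on both examples. Let $y$ cover $x_1$ and $x_2$, and let each of these cover $u$ and $v$, so that $e(P)=4$. Give $u$ and $y$ the same color, give the other three elements colors of their own, and let $\Gamma$ be the resulting $4$-cycle. Examples~\ref{ex:BW} and~\ref{ex:root} both give the hook lengths $1,1,3,3,5$ and the bound $8/3$. Using (H1) at $u$ and (H2) at $v$ gives $1,1,3,3,4$ and the bound $10/3$.
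\end{example}

\section{Some properties of toggles}\label{sec:toggle}

Fix a coloring of $P$. Let $F$ and $F\cup\{v\}$ be filters with $v\notin F$, and put $i=c(v)$. For $\sigma\in\OO(F)$, let $S_j(\sigma)$ be the sum of $\sigma$ over the elements of $F$ of color $j$.

By (C1), the elements of $F$ whose color is equal or adjacent to $i$ all lie above $v$. Let $v=x_0<x_1<\dots<x_r$ be the elements of $F\cup\{v\}$ of color $i$. The elements of $F$ of adjacent color are partitioned into sets $G_0,\dots,G_r$. Here $G_s$ is the gap between $x_s$ and $x_{s+1}$ for $s<r$, and $G_r$ consists of those above $x_r$. We write $\max G$, $\min G$ and $\Sigma G$ for the maximum, minimum and sum of $\sigma$ on $G$, with $\max\emptyset=0$.

By (C2), the upper covers of $x_s$ are the minimal elements of $G_s$. For $s\ge1$, the lower covers of $x_s$ in $F$ are the maximal elements of $G_{s-1}$. This has two consequences. First, the extensions of $\sigma$ to $\OO(F\cup\{v\})$ are obtained by giving $v$ any value that is at least
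\[
m_v(\sigma):=\max G_0 .
\]
Second, for $s\ge1$ the only constraint on $\sigma(x_s)$ is $\max G_s\le\sigma(x_s)\le\min G_{s-1}$. The \emph{toggle} $\tau_v:\OO(F)\to\OO(F)$ reflects each of these intervals,
\[
(\tau_v\sigma)(x_s)=\max G_s+\min G_{s-1}-\sigma(x_s)\qquad(1\le s\le r),
\]
and keeps all other values. The endpoints of the intervals do not involve color $i$. So $\tau_v$ is a continuous, volume-preserving involution, and it preserves integer points and the function $m_v$.

\begin{lem}\label{lem:defect}
For $\sigma\in\OO(F)$ we have
\[
m_v(\sigma)+S_i(\tau_v\sigma)=\sum_{j\text{ adjacent to }i}S_j(\sigma)-S_i(\sigma)-\delta_v(\sigma),
\]
where $\delta_v(\sigma)\ge0$. The function $\delta_v$ vanishes identically if and only if $|G_s|=2$ for all $s<r$ and $|G_r|\le1$.
\end{lem}

\begin{proof}
The left side equals $\sum_{s<r}(\max G_s+\min G_s)+\max G_r-S_i(\sigma)$. Hence
\[
\delta_v(\sigma)=\sum_{s<r}\bigl(\Sigma G_s-\max G_s-\min G_s\bigr)+\bigl(\Sigma G_r-\max G_r\bigr).
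\]
Each term is nonnegative, because $\sigma\ge0$ and $|G_s|\ge2$ for $s<r$. All terms vanish under the stated conditions. If one of the conditions fails, then the constant map $\sigma=1$ gives a positive term.
\end{proof}

\section{The inequality for posets}\label{sec:ineq}

Fix a coloring and a hook array. List the elements of $P$ as $v_1,\dots,v_n$ so that each $F_k=\{v_1,\dots,v_k\}$ is a filter. We define maps $\Phi_k:\RR_{\ge0}^{F_k}\to\OO(F_k)$ recursively, starting with the empty filter. Given $t\in\RR_{\ge0}^{F_k}$, put $v=v_k$ and $\sigma=\Phi_{k-1}(t|_{F_{k-1}})$. Let $\Phi_k(t)$ agree with $\tau_v\sigma$ on $F_{k-1}$, and set
\begin{equation}\label{eq:insert}
\Phi_k(t)(v)=\langle a_v,t\rangle-S_{c(v)}(\tau_v\sigma).
\end{equation}
The inner product makes sense because $a_v$ is supported on $F_k$. Since $a_v(v)=1$, we can also write
\begin{equation}\label{eq:excess}
\Phi_k(t)(v)=m_v(\sigma)+t_v+\varepsilon_v,
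\end{equation}
where the \emph{excess} $\varepsilon_v$ depends only on $t|_{F_{k-1}}$.

\begin{lem}\label{lem:injection}
The following hold for every $k$.
\begin{enumerate}
\item We have $\varepsilon_{v_k}\ge0$, so $\Phi_k$ does take values in $\OO(F_k)$.
\item If $u$ is the smallest element of its color in $F_k$, then $S_{c(u)}(\Phi_k(t))=\langle a_u,t\rangle$.
\item The map $\Phi_k$ is continuous, injective and volume-preserving, and $\Phi_k(t)$ is integral if and only if $t$ is.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $k$ and keep the notation $v$ and $\sigma$. The elements of $N(v)$, and $v^+$ if it exists, are the smallest elements of their colors in $F_{k-1}$. So Lemma~\ref{lem:defect} and statement (2) for $k-1$ give
\begin{equation}\label{eq:H1}
\varepsilon_v=\Bigl\langle a_v-\one_v-\sum_{u\in N(v)}a_u+a_{v^+},\ t\Bigr\rangle+\delta_v(\sigma).
\end{equation}
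This is nonnegative if (H1) holds at $v$.

If (H2) holds at $v$, then the color $c(v)$ does not occur in $F_{k-1}$, so $\varepsilon_v=\langle a_v-\one_v,t\rangle-m_v(\sigma)$. This is zero if $v$ is maximal. Otherwise, every upper cover $u$ of $v$ satisfies
\begin{equation}\label{eq:H2}
\sigma(u)\le S_{c(u)}(\sigma)=\langle a_u,t\rangle\le\langle a_v-\one_v,t\rangle,
\end{equation}
and again $\varepsilon_v\ge0$. This proves (1).

Statement (2) holds for the color $c(v)$ by \eqref{eq:insert}, and the values on the other colors have not changed.

Finally, $\Phi_k$ acts on the coordinates in $F_{k-1}$ by $\tau_v\circ\Phi_{k-1}$. Its last coordinate is $t_v$ plus a continuous function of $t|_{F_{k-1}}$, and this function is integral at integer points. This triangular form gives (3).
\end{proof}

For a $P$-partition $\sigma$ put $z^\sigma=\prod_x z_{c(x)}^{\sigma(x)}$, and for $\eta=\sum_i k_i\alpha_i$ put $z^\eta=\prod_i z_i^{k_i}$.

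\begin{thm}\label{thm:colored}
For every coloring of $P$ and every hook array, we have
\[
\sum_\sigma z^\sigma\ \ge\ \prod_{x\in P}\frac1{1-z^{\eta_x}}\quad\text{coefficientwise,}
\qquad\text{and}\qquad
e(P)\ \ge\ \frac{n!}{\prod_{x\in P}h(x)}.
\]
Each of these is an equality if and only if $\Phi_n$ maps onto $\OO(P)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:injection}(2), we have $\sum_iS_i(\Phi_n(t))\alpha_i=\sum_xt_x\eta_x$. In particular $\Phi_n(0)=0$. Taking $t=\one_x$ and using injectivity, we see that $\eta_x$ is nonnegative and nonzero. Moreover, $\Phi_n$ injects $\NN^P$ into the set of $P$-partitions, with $z^{\Phi_n(t)}=\prod_x(z^{\eta_x})^{t_x}$. This proves the first inequality.

Let $X$ be the image of $\Phi_n$. Since $\Phi_n$ preserves volume and $|\Phi_n(t)|=\sum_xh(x)t_x$, we have
\[
\int_X\exp(-|\sigma|)\,d\sigma=\prod_{x\in P}\frac1{h(x)}.
\]
The second inequality now follows from \eqref{eq:volume}.

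As $h\ge1$, the continuous map $\Phi_n$ is proper, so $X$ is closed. If $X\ne\OO(P)$, then its complement in the full-dimensional cone $\OO(P)$ has positive measure, and the second inequality is strict. By \eqref{eq:volume}, the first is then not an equality, even after setting all $z_i=q$. If $X=\OO(P)$, then $\Phi_n$ is a bijection on integer points by Lemma~\ref{lem:injection}(3), and both are equalities.
\end{proof}

\section{Equality and $d$-complete posets}\label{sec:eq}

\begin{lem}\label{lem:onto}
The map $\Phi_n$ is onto if and only if every excess $\varepsilon_v$ vanishes identically. In this case every $\Phi_k$ is onto.
\end{lem}

\begin{proof}
The points of $\OO(F_k)$ are the maps $\tau_v\sigma$, for $\sigma\in\OO(F_{k-1})$, extended to $v=v_k$ by a value that is at least $m_v(\sigma)$. By \eqref{eq:excess} and the injectivity of $\Phi_{k-1}$, all of them are attained if and only if $\Phi_{k-1}$ is onto and $\varepsilon_v$ vanishes identically.
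\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FC}]
Take the colored poset attached to $w$ by Theorem~\ref{thm:dictionary}(1), and apply Theorem~\ref{thm:colored} to its root array. By Example~\ref{ex:root}, this gives the inequality. For the root array, \eqref{eq:H1} reads $\varepsilon_v=\delta_v(\sigma)$. By Lemmas~\ref{lem:defect} and~\ref{lem:onto}, equality therefore holds if and only if the coloring is flat. By Theorem~\ref{thm:dictionary}(2), this means that $w$ is dominant minuscule.
\end{proof}

For other hook arrays, equality can hold with a coloring that is not flat. The next two lemmas show that the underlying poset is still $d$-complete.

\begin{lem}\label{lem:necessary}
If $\Phi_n$ is onto, then the coloring has the following properties.
\begin{enumerate}
\item[(E1)] Every gap has exactly two elements.
\item[(E2)] Every top has at most one upper cover, and this cover is also a top.
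\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:onto}, at each step $\varepsilon_v=0$ and $\sigma$ ranges over all of $\OO(F_{k-1})$.

If (H1) holds at $v$, then $\delta_v$ vanishes identically by \eqref{eq:H1}. The lower end of a gap is not a top, so it satisfies (H1), and Lemma~\ref{lem:defect} gives (E1). If a top $v$ satisfies (H1), then the same lemma shows that at most one element of adjacent color lies above $v$. This implies (E2) for $v$.

Now let $v$ be a top that satisfies (H2). Then $m_v(\sigma)=\langle a_v-\one_v,t\rangle$. Taking $\sigma=1$ in \eqref{eq:H2} shows that each upper cover $u$ of $v$ is the only element of its color in the filter $F_{k-1}$. Hence $u$ is a top, and $\sigma(u)=\langle a_u,t\rangle$ for all $t$. It follows that $\max_u\langle a_u,t\rangle$, taken over the upper covers of $v$, is a linear function of $t$. If there were two upper covers $u\ne u'$, this function would equal $1$ at each of $\one_u$, $\one_{u'}$ and $\one_u+\one_{u'}$, because the upper covers are pairwise incomparable. This is a contradiction.
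\end{proof}

\begin{lem}\label{lem:recolor}
If $P$ has a coloring that satisfies {\rm(E1)} and {\rm(E2)}, then $P$ has a flat coloring.
\end{lem}

\begin{proof}
Each member of a two-element gap is minimal or maximal in that gap. Therefore:
\begin{equation}\label{eq:witness}
\text{each member of a gap covers its lower end or is covered by its upper end.}
\end{equation}
Choose a coloring satisfying (E1) and (E2) with as many colors as possible. By \eqref{eq:witness}, deleting the edges of $\Gamma$ that do not come from a covering relation changes no gap. So we may assume that every edge comes from a covering relation.

Suppose that this coloring is not flat. Then there are a top $b$ and an element $x>b$ of adjacent color that does not cover $b$. By (E2), the elements above $b$ form a chain of tops. Let $y$ be the element of this chain that is covered by $x$, so that $b<y<x$.

All elements of color $c(b)$ are at most $b$, so none of them is in a covering relation with $x$. Since the edge between $c(b)$ and $c(x)$ comes from a covering relation, $x$ is not the only element of its color. Let $x'$ be the next smaller one. It is comparable to $b$ and is not a top, so $x'<b$. The gap between $x'$ and $x$ contains $b$ and $y$, and hence equals $\{b,y\}$. Thus $b$ is the only upper cover of $x'$.

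Give $x$ a new color of its own, and again let $\Gamma$ consist of the edges that come from covering relations. Then (C2) holds. Elements whose new colors are equal or adjacent had equal or adjacent colors before, so (C1) holds. Every pair of consecutive elements of one color was such a pair before, and by \eqref{eq:witness} its gap is unchanged. So (C3) and (E1) hold. The only new top is $x'$, and its unique upper cover is the top $b$, so (E2) holds. This contradicts the maximality of the number of colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poset}]
Put $z_i=q$ in Theorem~\ref{thm:colored}. This gives both inequalities, and each is an equality exactly when $\Phi_n$ is onto. If $\Phi_n$ is onto, then $P$ is $d$-complete by Lemmas~\ref{lem:necessary} and~\ref{lem:recolor} and Theorem~\ref{thm:dictionary}(3). Conversely, a $d$-complete poset has a flat coloring, and we saw in the proof of Corollary~\ref{cor:FC} that its root array gives equality.
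\end{proof}

\begin{remark}
The argument does not assume \eqref{eq:PP}; it proves \eqref{eq:PP} and its colored form. On the other hand, Theorem~\ref{thm:poset} does not classify all posets whose generating function is a product of the form \eqref{eq:PP}. Some such posets are not $d$-complete \cite{IT}, and the theorem shows that their exponents are not admissible hook functions.
\end{remark}

\section{The Capelli operator}\label{sec:capelli}

Fix an integer $n\ge1$ and a finite set of column indices. Let $\Lambda$ be the exterior algebra over $\CC$ on generators $\xi_{a,j}$, where $j$ is a column and $a\in[n]=\{1,\dots,n\}$ is a \emph{label}. We declare the monomials orthonormal. The unitary group $U(n)$ acts on $\Lambda$ through the labels.

Let $J=\{j_1<\dots<j_m\}$ be a set of columns. The group $U(m)$ acts on $\Lambda$ through the columns in $J$. For $u\in\CC^n$ put
\[
\omega_J(u)=\prod_{p=1}^m\Bigl(\sum_{a=1}^n u_a\xi_{a,j_p}\Bigr).
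\]
Let $T(u)$ be left multiplication by $\omega_J(u)$, and expand it as $T(u)=\sum_\gamma u^\gamma T_\gamma$ over the multi-indices $\gamma\in\NN^n$ of size $m$. Define
\[
K=\sum_\gamma\gamma!\,T_\gamma T_\gamma^*,\qquad\text{where }\gamma!=\prod_a\gamma_a!.
\]
This positive semidefinite operator is a form of the Capelli operator. It preserves the degree in each label and in each column.

Write $\Lambda=\Lambda_J\otimes\Lambda'$, where $\Lambda_J$ is generated by the columns in $J$ and $\Lambda'$ by the other columns. Then $K$ acts only on the first factor. We use skew Howe duality \cite[Theorem~4.1.1]{Howe}: under $U(n)\times U(m)$, the space $\Lambda_J$ is a sum of pairwise non-isomorphic irreducible modules
\[
\Lambda_\mu=V_{\mu'}\otimes W_\mu,\qquad n\ge\mu_1\ge\dots\ge\mu_m\ge0.
\]
Here $V_{\mu'}$ and $W_\mu$ have highest weights $\mu'$ and $\mu$, and $\Lambda_\mu$ contains the monomial $\xi_\mu=\prod_p\prod_{a\le\mu_p}\xi_{a,j_p}$.

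\begin{lem}\label{lem:eigen}
The operator $K$ commutes with $U(n)$, and it acts on $\Lambda_\mu\otimes\Lambda'$ by the scalar
\[
\kappa_\mu=\prod_{p=1}^m(\mu_p+m-p).
\]
\end{lem}

\begin{proof}
The operator $K$ is the mean of $T(u)T(u)^*$ over a standard complex Gaussian vector $u$, so it commutes with $U(n)$. An element $g\in U(m)$ multiplies $\omega_J(u)$ by $\det g$, so $K$ also commutes with $U(m)$. By Schur's lemma, $K$ is a scalar on $\Lambda_\mu$. This scalar is
\[
\sum_\gamma\gamma!\,\|T_\gamma^*\xi_\mu\|^2=\sum_{(a_1,\dots,a_m)}\gamma(a_1,\dots,a_m)!,
\]
where $1\le a_p\le\mu_p$ and $\gamma(a_1,\dots,a_m)$ records the multiplicities of the labels. Choose $a_m,a_{m-1},\dots,a_1$ in this order. The choice $a_p=a$ multiplies $\gamma!$ by $1+\#\{p'>p:a_{p'}=a\}$. All earlier choices are at most $\mu_p$, so the sum of this factor over $a\le\mu_p$ is $\mu_p+m-p$.
\end{proof}

For columns $j\ne k$, let $E_{jk}$ be the derivation of $\Lambda$ that sends each $\xi_{a,k}$ to $\xi_{a,j}$ and kills the other generators.

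\begin{lem}\label{lem:norm}
Let $y\in\Lambda$ be nonzero and homogeneous of degree $d_p\ge1$ in column $j_p$, for $1\le p\le m$. Put $H=\prod_p(d_p+m-p)$. Then
\[
\langle Ky,y\rangle\le H\|y\|^2.
\]
If equality holds, then $Ky=Hy$, and $E_{jk}y=0$ for all $j<k$ in $J$.
\end{lem}

\begin{proof}
Let $\nu$ be the decreasing rearrangement of $d=(d_1,\dots,d_m)$. If $y$ has a nonzero component in $\Lambda_\mu\otimes\Lambda'$, then $d$ is a weight of $W_\mu$, so $\mu$ dominates $\nu$. Then the decreasing sequence $(\mu_p+m-p)_p$ majorizes the decreasing positive sequence $(\nu_p+m-p)_p$. By strict concavity of the logarithm, $\kappa_\mu\le\kappa_\nu$, with equality only if $\mu=\nu$.

If $d_p<d_{p+1}$, then exchanging these two entries lowers $(d_p+m-p)(d_{p+1}+m-p-1)$ by $d_{p+1}-d_p$. Hence $\kappa_\nu\le H$, with equality only if $d=\nu$. Together with Lemma~\ref{lem:eigen}, this proves the inequality.

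In the case of equality, $d$ is a partition and $y\in\Lambda_d\otimes\Lambda'$. So $Ky=Hy$. Also $y$ has the highest weight $d$ for $U(m)$, so the raising operators $E_{jk}$ kill it.
\end{proof}

\section{The inequality for diagrams}\label{sec:diagram}

\subsection{Adding a row}

Let $D$ be a diagram with at most $n$ cells. Let $R$ be the sum of the permutations of $D$ that preserve each row, and let $C$ be the signed sum of those that preserve each column. The Specht module of $D$ is the left ideal generated by $CR$ in the group algebra of the symmetric group on $D$. So $f^D$ is the rank of $CR$ in the regular representation.

Let $J_1,J_2,\dots$ be the sets of columns met by the nonempty rows of $D$, and put
\[
M(D)=\operatorname{span}\{\omega_{J_1}(u_1)\,\omega_{J_2}(u_2)\cdots:\ u_1,u_2,\dots\in\CC^n\}\subseteq\Lambda .
\]
This is the $U(n)$-module obtained from $(\CC^n)^{\otimes D}$ by symmetrizing the rows and then antisymmetrizing the columns. For $A\subseteq[n]$ with $|A|=|D|$, let $M(D)_A$ be the weight space in which each label of $A$ occurs once. The corresponding weight space of $(\CC^n)^{\otimes D}$ is the regular representation. Therefore $\dim M(D)_A=f^D$.

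From now on $D$ has exactly $n\ge1$ cells. We take $J=\{j_1<\dots<j_m\}$ to be the set of columns met by its top row, and we let $D'$ be $D$ without this row. If column $j_p$ of $D$ has $d_p$ cells, then its top cell has hook length $d_p+m-p$. So the number $H$ of Lemma~\ref{lem:norm} is the product of the hook lengths in the top row, and that lemma applies to every nonzero $y\in M(D)$.

\begin{lem}\label{lem:row}
We have
\[
\frac{f^D}{n!}\ \ge\ \frac1H\cdot\frac{f^{D'}}{(n-m)!}.
\]
If equality holds, then $Ky=Hy$ and $T_\gamma^*y\in M(D')$ for all $y\in M(D)$ and all $\gamma$.
\end{lem}

\begin{proof}
For an $m$-subset $B$ of $[n]$, write $T_B$ for $T_\gamma$ with $\gamma$ the indicator vector of $B$. Let $\Pi_B$ be the orthogonal projection of $\Lambda$ onto $M(D')_{[n]\setminus B}$. Since $T(u)$ maps $M(D')$ into $M(D)$ for all $u$, so does $T_B$. Hence the positive semidefinite operator
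\[
L=\sum_BT_B\Pi_BT_B^*
\]
has its image in $M(D)_{[n]}$.

The operator $T_B$ multiplies by a sum of $m!$ distinct monomials whose labels lie in $B$. So $\|T_Bx\|^2=m!\,\|x\|^2$ for $x\in M(D')_{[n]\setminus B}$, and
\[
\operatorname{tr}L=\binom nm m!\,f^{D'}.
\]
On the other hand, for $y\in M(D)_{[n]}$, Lemma~\ref{lem:norm} gives
\begin{equation}\label{eq:chain}
\langle Ly,y\rangle=\sum_B\|\Pi_BT_B^*y\|^2\le\sum_B\|T_B^*y\|^2=\langle Ky,y\rangle\le H\|y\|^2 .
\end{equation}
Here we used that $T_\gamma^*y=0$ if some entry of $\gamma$ exceeds $1$. Thus $\operatorname{tr}L\le Hf^D$, which is the stated inequality.

If equality holds, then both inequalities in \eqref{eq:chain} are equalities for all $y\in M(D)_{[n]}$. So these $y$ satisfy $Ky=Hy$ and $T(u)^*y\in M(D')$ for all $u$. The vectors of $M(D)$ with these two properties form a $U(n)$-submodule. Every irreducible polynomial representation of $U(n)$ of degree $n$ has a nonzero vector of weight $(1,\dots,1)$. So a submodule that contains $M(D)_{[n]}$ is all of $M(D)$.
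\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagram}]
The cells of $D'$ have the same hooks in $D'$ as in $D$. So the inequality follows from Lemma~\ref{lem:row} by induction on the number of rows.

Call a component \emph{straight} if it becomes a Young diagram when the rows and columns that it does not meet are deleted. The Specht module of $D$ is induced from the tensor product of the Specht modules of its components. So if all components are straight, then equality holds by \eqref{eq:FRT}.

Conversely, suppose that equality holds for $D$. Then it holds for $D'$ and in Lemma~\ref{lem:row}. By induction, the components of $D'$ are straight. Number the nonempty rows of $D$ by $1,2,\dots$ from the top, and regard each column as a set of rows. The monomial
\[
y=\prod_{(i,j)\in D}\xi_{i,j}
\]
lies in $M(D)$. By Lemmas~\ref{lem:row} and~\ref{lem:norm}, we have $E_{jk}y=0$ for $j<k$ in $J$. This says that column $k$ is contained in column $j$. So the columns in $J$ are nested and decrease from left to right. In particular, they meet at most one component $Q$ of $D'$. If they meet none, or if $J$ contains all columns of $Q$, then the component of the top row is straight and we are done.

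Otherwise $Q$ has a column $j\in J$ and a column $k\notin J$. The top row $i$ of $Q$ meets both. Let $\gamma$ have the entry $m-1$ at the label $1$, the entry $1$ at the label $i$, and zeros elsewhere. By Lemma~\ref{lem:row}, the space $M(D')$ contains
\[
x=T_\gamma^*y=\sum_{l\in J,\ (i,l)\in D}\pm\,x_l,
\]
where $x_l$ is obtained from $\prod_{(i',j')\in D'}\xi_{i',j'}$ on replacing $\xi_{i,l}$ by $\xi_{1,l}$. Since $Q$ is straight, one of the columns $j$ and $k$ of $D'$ contains the other.

Suppose that column $j$ of $D'$ is contained in column $k$. Then $E_{kj}$ kills the factor $\omega_{J_{i'}}(u)$ of each row $i'$ of $D'$, so it kills $M(D')$. But $E_{kj}x$ has exactly one term that contains $\xi_{1,k}$, and this term comes from $x_j$. This is a contradiction.

Suppose that column $k$ of $D'$ is contained in column $j$. Then in the same way $E_{jk}$ kills $M(D')$. The terms of $E_{jk}x$ that contain $\xi_{1,j}$ make up $\pm E_{jk}x_j$. This is nonzero, because $x_j$ contains $\xi_{i,k}$ but not $\xi_{i,j}$. This is again a contradiction.
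\end{proof}

\subsection{Reduced words of permutations}

The Rothe diagram of a permutation $w$ is
\[
D(w)=\{(i,w_j): i<j,\ w_i>w_j\}.
\]
It has $\ell(w)$ cells. It is itself a Young diagram, with its corner at $(1,1)$, if and only if $w$ avoids $132$. By a theorem of Kra\'skiewicz \cite{Kraskiewicz} (see also \cite{RS}), we have $f^{D(w)}=|\Red(w)|$.

\begin{proof}[Proof of Corollary~\ref{cor:perm}]
The inequality is Theorem~\ref{thm:diagram} for $D(w)$. The diagrams of the direct summands of $w$ share no row or column, so equality holds if every summand avoids $132$.

For the converse we may assume that $w$ is indecomposable and of size at least $2$, so that its inversion graph is connected. If $(i,j)$ and $(j,k)$ are inversions, then so is $(i,k)$, and its cell shares a row with the first and a column with the second. Hence $D(w)$ has only one component, and equality forces this component to be straight. As $w_1\ne1$, row $1$ and column $1$ are nonempty. Therefore the nonempty rows are those meeting column $1$, namely $1,\dots,w^{-1}(1)-1$. Likewise the nonempty columns are $1,\dots,w_1-1$. So $D(w)$ is itself a Young diagram, and $w$ avoids $132$.
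\end{proof}

\begin{remark}
Fomin, Greene, Reiner and Shimozono \cite{FGRS} showed that $|\Red(w)|$ is the number of bijective labellings of $D(w)$ in which every hook is balanced. In a uniformly random labelling, the hook of $x$ is balanced with probability $1/h(x)$. So Corollary~\ref{cor:perm} says that all hooks are balanced at least as often as they would be if these events were independent.
\end{remark}

\begin{remark}
Permuting the rows or the columns of $D$ does not change $f^D$, so each arrangement gives a bound. For a Young diagram rotated by $180^\circ$ we recover the inequality between hooks and anti-hooks from \cite{MPP,PPS}.

Rearranging $D(w)$ as $\{(i,-j):i<j,\ w_i>w_j\}$ gives the inversion $(i,j)$ the hook length
\[
j-i+\#\{k:i<k<j,\ w_i>w_k>w_j\}=\frac{\ell(w)+\ell(t)-\ell(wt)}2,
\]
where $t$ is the transposition of $i$ and $j$. For $321$-avoiding $w$ this is the height $j-i$, and the bound agrees with Corollary~\ref{cor:FC} for $w^{-1}$. The right side makes sense in any Coxeter group. We do not know whether these hook lengths give a lower bound for $|\Red(w)|$ for all elements of the Weyl groups of types $D$ and $E$.
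\end{remark}

\end{document}
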